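\documentclass[11pt,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{deft}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Alg}{\mathcal{N}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Density of states for mixing potentials]{Continuity estimates for the density of states of Schr\"odinger operators with mixing potentials}
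\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the operator $-\Delta+V$ in $\R^d$, $d\geq 2$, when $V$ is a bounded, $\R^d$-stationary and rapidly mixing random field. No smoothness, sign condition or regularity of the law is assumed. We prove that the integrated density of states is log-H\"older continuous at all energies, with every exponent smaller than one. This solves Simon's continuity problem for this class of potentials in all dimensions; the theorem of J.~Bourgain and A.~Klein \cite{BKl} covers $d\leq3$. We also prove that, almost surely, no nonzero solution decays like $\exp(-|x|^{1+\delta})$ with $\delta>0$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(\Omega,\F,\Prob)$ be a standard probability space with a jointly measurable, measure preserving action $(T_x)_{x\in\R^d}$, where $d\geq2$. We consider the random Schr\"odinger operator
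\[
H:=D^2+V,\qquad V(x)=V(x,\omega)=v(T_x\omega),
\]
where $D=-i\nabla$ and $v$ is a bounded measurable function on $\Omega$. We call such a potential \emph{stationary}. When $V$ is real, the density of states measure of $H$ is
\begin{equation}\label{dos}
\nu(I):=\E\Tr\big(\one_{Q_0}\one_I(H)\one_{Q_0}\big),\qquad Q_0=[0,1)^d,\quad I\subset\R,
\end{equation}
and its distribution function is the integrated density of states (IDS). For ergodic potentials, $\nu$ is the almost sure limit of the eigenvalue counting measures of large cubes, divided by their volumes \cite{PF}.

The question addressed here is whether the IDS is continuous, that is, whether $\nu$ has no atoms. It is Problem 14 in Simon's list \cite{Si}. The known results mostly come from two kinds of arguments:
\begin{itemize}
\item Deterministic arguments. They apply to all bounded potentials, but only when $d\leq 3$.
\item Averaging arguments. They apply in every dimension, but need random parameters with a continuous distribution which move the eigenvalues in a controlled way.
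\end{itemize}

Our only assumption on the law of the stationary potential is that distant regions are almost independent. For a Borel set $S\subset\R^d$, let $\F(S)$ be the $\sigma$-algebra generated by the null sets and by the variables $\int_S Vf\,dx$, $f\in L^1(\R^d)$. Distances between sets are taken in the maximum norm. For $1\leq r\leq R$, the strong mixing coefficient is
\[
\alpha(r,R):=\sup|\Prob(\mathsf A\cap \mathsf B)-\Prob(\mathsf A)\Prob(\mathsf B)|,
\]
the supremum being over $\mathsf A\in\F(S)$, $\mathsf B\in\F(S')$ and $S,S'\subset[-R,R]^d$ with $\dist(S,S')\geq r$.

\begin{deft}\label{admissible}
Given $M>0$, the {\bf class of admissible potentials} $\mathscr V(M)$ consists of the complex-valued stationary potentials with $|V|\leq M$ for which there are constants $b$ and $C_N$ such that
\begin{equation}\label{mixing}
\alpha(r,R)\leq C_N R^{b}r^{-N}\qquad\text{for all } N\geq1,\quad 1\leq r\leq R.
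\end{equation}
\end{deft}

Every bounded stationary field with a finite range of dependence is admissible. One example is $\Phi(\sum_i\lambda_i f(x-x_i))$, where $(x_i)$ is a Poisson process with independent identically distributed marks $\lambda_i$, the profile $f$ is bounded and compactly supported, and $\Phi$ is any bounded Borel function. Another is the sign of a stationary Gaussian field with compactly supported covariance.

\begin{thm}\label{main_ids}
Let $d\geq2$ and let $V\in\mathscr V(M)$ be real-valued. For every $\theta\in(0,1)$ and $E_0>0$ there exists $C>0$ such that
\[
\nu([E-\eps,E+\eps])\leq C\,|\log\eps|^{-\theta}
\]
for all $E\in[-E_0,E_0]$ and $0<\eps\leq1/2$. In particular, the IDS is continuous.
\end{thm}

The same method gives a weak form of Landis' conjecture for admissible potentials. We write $B_R$ for the Euclidean ball of radius $R$ centered at the origin.

\begin{thm}\label{main_landis}
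Let $d\geq2$ and $V\in\mathscr V(M)$. The following holds almost surely. For all $\delta,E_0>0$ there exists $R_0=R_0(\omega,\delta,E_0)$ such that
\[
\|u\|_{L^2(B_{2R}\setminus B_R)}\geq \exp(-R^{1+\delta})\,\|u\|_{L^2(B_R)}
\]
whenever $R\geq R_0$, $E\in[-E_0,E_0]$ and $u\in H^2(B_{2R})$ solves $Hu=Eu$ in $B_{2R}$. In particular, if $Hu=Eu$ in $\R^d$ for some real $E$ and $|u(x)|\leq C\exp(-|x|^{1+\delta})$ for some $\delta>0$, then $u=0$.
\end{thm}

Theorem \ref{main_ids} does not settle Simon's problem for arbitrary ergodic potentials, because \eqref{mixing} is essential to the proof. Nor does it cover alloy-type models that are stationary only under a lattice; see Remark \ref{lattice}.

In what follows, $a\lesssim a'$ means $a\leq Ca'$. The constant may depend on $d$, $M$, $E_0$, the constants in \eqref{mixing} and fixed auxiliary exponents, but not on $E$, $\eps$ or the large parameter $\tau$.\\

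Let us place these theorems in the literature. Craig and Simon used subharmonicity to prove log-H\"older continuity with exponent one, on the line \cite{CS1} and for discrete operators in any dimension \cite{CS2}; see also \cite{DS}. For periodic potentials, continuity follows from the work of Thomas \cite{Th}. The closest result to ours is that of Bourgain and Klein \cite{BKl}. They treated all bounded potentials and obtained the exponents $1/4$ for $d=2$ and $1/8$ for $d=3$. In higher dimensions, continuity usually follows from a Wegner estimate. We refer to \cite{CHK} for alloy-type models with nonatomic couplings, to \cite{HK} for single-site potentials that change sign, and to \cite{Ve} for Gaussian fields. For Anderson models with singular couplings, Germinet and Klein \cite{GK} proved log-H\"older continuity in the region of localization.

The restriction $d\leq3$ in \cite{BKl} comes from the exponent $4/3$ in the unique continuation estimate of Bourgain and Kenig \cite{BKe}. Meshkov \cite{Me} constructed bounded complex potentials with solutions decaying like $\exp(-c|x|^{4/3})$, so this exponent cannot be lowered for all bounded complex potentials. For real potentials in the plane, the exponent one was reached, up to a logarithmic factor, in \cite{LMNN}. Theorem \ref{main_landis} shows that in every dimension, and also for complex potentials, Meshkov's phenomenon has probability zero under \eqref{mixing}.\\

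Both theorems follow from one estimate for the conjugated operator
\begin{equation}\label{conjugated}
P_\tau:=e^{\tau x_1}(H-E)e^{-\tau x_1}=p(D)+V-E,\qquad p(\xi)=|\xi|^2-\tau^2+2i\tau\xi_1.
\end{equation}
We show that, per unit volume, $P_\tau$ has at most $\tau^{d+1-2L}$ singular values below $\tau^{-L}$, for any fixed integer $L\geq2$ and large $\tau$. To pass from $P_\tau$ to $H$, we apply the two-constants theorem to a regularized determinant, as a function of a complex quasimomentum. This step combines the complexification of Thomas \cite{Th} with subharmonicity in the spirit of \cite{CS1,Br}, and it produces the logarithmic modulus.

The set $\{|p|\lesssim 1\}$ has measure of order $\tau^{d-4}$. Hence, in high dimensions, the bound $|V|\leq M$ alone gives no useful estimate for $P_\tau$. Instead we reduce the equation, in finitely many steps, to thinner and thinner neighborhoods of the sphere $\{p=0\}$. Each step is a truncated version of the smooth Feshbach map \cite{BCFS}, after which the mean of the effective perturbation is absorbed into the symbol. The iteration closes because $\{p=0\}$ has codimension two. When the thickness of the neighborhood is divided by $\lambda$, random cancellations divide the size of the perturbation by almost $\lambda$, so its relative size hardly grows. The use of such cancellations near an energy surface goes back to Bourgain \cite{Bo}; see also \cite{CM}. We obtain them from a noncommutative square function inequality. Black, Drogin and Hern\'andez \cite{BDH} used the noncommutative Khintchine inequality in a similar way for weakly disordered evolutions.\\

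Section \ref{sec_trace} introduces the trace per unit volume and a calculus of local random operators. Section \ref{sec_conj} contains the estimate for $P_\tau$. Theorem \ref{main_ids} is proved in Section \ref{sec_ids} and Theorem \ref{main_landis} in Section \ref{sec_landis}. The cancellation estimate, Theorem \ref{cancellation}, is proved in the Appendix, which is the only place where \eqref{mixing} is used directly.

\section{Trace per unit volume and local random operators}\label{sec_trace}

Let $(\mathsf t_xf)(y)=f(x+y)$. We denote by $\Alg$ the algebra of essentially bounded, weakly measurable families $A(\omega)$ of operators on $L^2(\R^d)$ such that, for each $x$, one has $A(T_x\omega)=\mathsf t_xA(\omega)\mathsf t_x^*$ almost surely. The norm $\|A\|$ is the essential supremum of the operator norms. It is standard that $\Alg$ is a von Neumann algebra and that
\[
\T(A):=\E\Tr(\one_{Q_0}A\one_{Q_0}),\qquad A\geq0,
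\]
is a faithful normal semifinite trace on it; see \cite{BGKS,LPV} for this framework. The algebra contains $V$, the bounded Fourier multipliers, and the spectral projections of $|P_\tau|$ and, for real $V$, of $H$. Thus \eqref{dos} reads $\nu(I)=\T(\one_I(H))$.

Set $\|A\|_2=\T(A^*A)^{1/2}$. We have $\|AB\|_2\leq\min(\|A\|\|B\|_2,\|A\|_2\|B\|)$ and
\begin{equation}\label{HS}
\E\|\one_SA\|_{\HS}^2=|S|\,\|A\|_2^2,\qquad \|m(D)\|_2^2=(2\pi)^{-d}\int|m(\xi)|^2\,d\xi,
\end{equation}
where $\HS$ denotes the Hilbert--Schmidt norm. The weak expectation $\E A$ commutes with all translations, so it is a Fourier multiplier. By Jensen's inequality, $\|\E A\|\leq\|A\|$ and $\|\E A\|_2\leq\|A\|_2$.

\begin{lem}\label{comparison}
Let $\Pi,\Pi'\in\Alg$ be orthogonal projections and let $X\in\Alg$. If $\Pi'X$ is almost surely injective on $\Ran\Pi$, then $\T(\Pi)\leq\T(\Pi')$.
\end{lem}

\begin{proof}
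The partial isometry $Y\in\Alg$ in the polar decomposition of $\Pi'X\Pi$ satisfies $Y^*Y=\Pi$ and $YY^*\leq\Pi'$. Hence $\T(\Pi)=\T(YY^*)\leq\T(\Pi')$.
\end{proof}

For $S\subset\R^d$ we write $S^r=\{x:\dist(x,S)\leq r\}$.

\begin{deft}\label{local}
An operator $A\in\Alg$ is {\bf $r$-local} if $\one_SA\one_{S'}=0$ whenever $\dist(S,S')>r$, and if $\one_SA$ is weakly $\F(S^r)$-measurable for every bounded Borel set $S$.
\end{deft}

The potential $V$ is $r$-local for every $r\geq0$. A Fourier multiplier is $r$-local exactly when its convolution kernel is supported in $[-r,r]^d$. Sums and expectations of $r$-local operators are $r$-local. If $A$ is $r$-local and $B$ is $r'$-local, then $\one_SAB=(\one_SA)(\one_{S^r}B)$, and so $AB$ is $(r+r')$-local.

The operators below depend on $\tau$ and on $E\in[-E_0,E_0]$. All statements about them concern sufficiently large $\tau$ and are uniform in $E$. The next notation is modeled on the stochastic domination of \cite{EKY}.

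\begin{deft}\label{domination}
Let $a$ be a fixed real power of $\tau$. We say that $A\in\Alg$ is {\bf dominated} by $a$, and write $A\prec a$, if $\|A\|\leq\tau^C$ for some $C$ and if the following holds. For all $\delta,N>0$ and $\tau\geq\tau_0(\delta,N)$ there is a decomposition in $\Alg$
\begin{equation}\label{splitting}
A=A'+A'',\qquad \|A'\|\leq\tau^\delta a,\qquad \|A''\|_2\leq\tau^{-N}.
\end{equation}
\end{deft}

If $\|A\|\lesssim\tau^\delta a$ for every $\delta>0$, then $A\prec a$. Moreover, if $A\prec a$ and $B\prec a'$, then
\begin{equation}\label{rules}
A+B\prec\max(a,a'),\qquad AB\prec aa'.
\end{equation}
For the product, write $AB=A'B'+(A''B+A'B'')$. Domination also controls the expectation of a local operator at every frequency.

\begin{lem}\label{mean}
Let $A\prec a$ be $r$-local, with $1\leq r\leq\tau^C$. Then $\E A=\mu(D)$ for a smooth function $\mu$, and for every $\delta>0$ and every multi-index $\beta$,
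\[
\|\partial^\beta\mu\|_{L^\infty}\lesssim\tau^\delta a\,r^{|\beta|}.
\]
\end{lem}

\begin{proof}
The kernel of $\mu(D)$ is supported in $[-r,r]^d$. Thus $\mu$ is smooth, and Bernstein's inequality gives $\|\partial^\beta\mu\|_{L^\infty}\leq r^{|\beta|}\|\mu\|_{L^\infty}$. It remains to treat $\beta=0$.

Since $\|\mu\|_{L^\infty}\leq\|A\|$, the gradient of $\mu$ is bounded by a fixed power of $\tau$. Taking expectations in \eqref{splitting}, we get $\mu=\mu'+\mu''$ with $\|\mu'\|_{L^\infty}\leq\tau^\delta a$ and $\|\mu''\|_{L^2}\lesssim\tau^{-N}$. If $|\mu|>3\tau^\delta a$ at some point, then $|\mu''|\geq\tau^\delta a$ almost everywhere on a ball of radius $\tau^{-C'}$, with $C'$ independent of $N$. This is impossible when $N$ and $\tau$ are large.
\end{proof}

The following result expresses the cancellations in a centered local operator. Its proof is given in the Appendix.

\begin{thm}\label{cancellation}
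Let $\kappa>0$ and $\tau^\kappa\leq r\leq\tau^C$, and let $a$ and $\gamma$ be fixed powers of $\tau$. Let $W\prec a$ be $r$-local with $\E W=0$. Let $\Psi=\psi(D)$ be a $\tau^C$-local multiplier such that $\|\psi\|_{L^\infty}\lesssim1$, $\|\psi\|_{L^2}\leq\tau^C$ and
\[
\|\one_Q\Psi\|\lesssim\gamma\qquad\text{for every cube $Q$ of side $r$}.
\]
Then $\Psi W\Psi\prec\gamma a$.
\end{thm}

\section{The conjugated Schr\"odinger operator}\label{sec_conj}

In this section $V\in\mathscr V(M)$ may be complex-valued. The operator $P_\tau$ in \eqref{conjugated} has domain $H^2(\R^d)$. We prove the following bound on its small singular values.

\begin{prop}\label{key}
For every integer $L\geq2$ there exists $\tau_0$ such that
\[
\T\big(\one_{[0,\tau^{-L}]}(|P_\tau|)\big)\leq\tau^{d+1-2L}
\]
for all $\tau\geq\tau_0$ and $E\in[-E_0,E_0]$.
\end{prop}

\subsection{Neighborhoods of the characteristic set}
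We first record a version, stable under perturbation of the symbol, of the local estimates behind \cite{AH,SU}.

\begin{lem}\label{geometry}
Let $\sigma$ be a complex-valued function with $\|\sigma\|_{L^\infty}+\|\nabla\sigma\|_{L^\infty}\lesssim\tau^{1/2}$. Let $0<a\leq\tau$ and $Z=\{\xi:|p(\xi)+\sigma(\xi)|\leq2a\}$. Then, for large $\tau$ and every cube $Q$ of side $r$,
\[
|Z|\lesssim\tau^{d-4}a^2,\qquad \|\one_Q\one_Z(D)\|\lesssim ra/\tau.
\]
\end{lem}

\begin{proof}
On $Z$ we have $|p|\leq3\tau$, so $|\xi_1|\leq3/2$ and $\big||\xi|^2-\tau^2\big|\leq3\tau$. Hence $Z\subset\{|\xi|\leq2\tau\}$. Moreover, $Z$ splits into at most $2(d-1)$ Borel pieces, on each of which $\pm\xi_i\geq\tau/(2\sqrt d)$ for one fixed sign and one fixed index $i\geq2$. It suffices to consider a piece $Z'$ with $i=2$.

Let $\xi,\eta\in Z'$ differ only in their first two coordinates. Then
\[
p(\xi)-p(\eta)=(\xi_1+\eta_1+2i\tau)(\xi_1-\eta_1)+(\xi_2+\eta_2)(\xi_2-\eta_2).
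\]
Taking first the imaginary part and then the real part, we find
\[
\tau|\xi-\eta|\lesssim|p(\xi)-p(\eta)|\lesssim a+\tau^{1/2}|\xi-\eta|.
\]
Thus $|\xi-\eta|\lesssim a/\tau$. Every section of $Z'$ parallel to the $(\xi_1,\xi_2)$-plane therefore has area $\lesssim(a/\tau)^2$, and Fubini's theorem gives the bound on $|Z|$.

If $\widehat f$ is supported in $Z'$, the Cauchy--Schwarz inequality in $(\xi_1,\xi_2)$ and Plancherel's theorem in the other variables give
\[
\sup_{x_1,x_2}\|f(x_1,x_2,\cdot)\|_{L^2(\R^{d-2})}^2\lesssim(a/\tau)^2\|f\|_{L^2}^2.
\]
Integrating over a square of side $r$ proves the second bound.
\end{proof}

\subsection{Reduction to the characteristic set}
Fix $L\geq2$, and put $J=4(L-1)$ and $\kappa=1/(4J)\leq1/16$. For $0\leq j\leq J$ define
\[
\ell_j=\tau^{j/4},\qquad a_j=\tau/\ell_j,\qquad r_j=\tau^\kappa\ell_j,\qquad \lambda_j=\tau^{-1+j\kappa}.
\]
At step $j$, the frequencies that remain are those where the symbol has size at most about $a_j$. The effective perturbation has range about $r_j$ and relative size $\lambda_j$. Note that
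\begin{equation}\label{scales}
\lambda_j\leq\tau^{-3/4},\qquad \lambda_ja_j\leq1,\qquad a_j\geq a_J=\tau^{2-L}.
\end{equation}
Let $\Pi=\one_{[0,\tau^{-L}]}(|P_\tau|)$.

\begin{lem}\label{induction}
For $0\leq j\leq J$ there exist symbols $p_j=p+\sigma_j$ and operators $W_j,U_j\in\Alg$, with $U_0=\Pi$, which have the following properties.
\begin{itemize}
\item[(i)] The function $\sigma_j$ is smooth, $|\sigma_j|\lesssim\tau^{1/2}$, and $|\partial^\beta\sigma_j|\lesssim\tau^{1/2}r_j^{|\beta|-1}$ for $|\beta|\geq1$.
\item[(ii)] The operator $W_j$ is $C_jr_j$-local for some constant $C_j\geq1$, and it satisfies $\E W_j=0$ and $W_j\prec\lambda_ja_j$.
\item[(iii)] One has $\|U_j\|\leq1$, $\Ran U_j\subset H^2(\R^d)$ and $(p_j(D)+W_j)U_j\prec\tau^{-L}$.
\item[(iv)] If $j\geq1$, then $\|U_j\|_2^2\lesssim\tau^{d-4}a_j^2$, and $U_{j-1}=A_jU_j+\mathcal R_j$ with $A_j\prec1$ and $\mathcal R_j\prec\tau^{-2}$.
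\end{itemize}
\end{lem}

\begin{proof}
For $j=0$ take the constant $\sigma_0=\E V-E$ and $W_0=V-\E V$. The properties hold because $\lambda_0a_0=1$ and $\|P_\tau\Pi\|\leq\tau^{-L}$.

Assume that they hold for some $j<J$. We abbreviate
\[
W=W_j,\quad U=U_j,\quad \mathcal E=(p_j(D)+W)U,\quad a=a_{j+1},\quad \ell=\ell_{j+1},\quad r=r_{j+1}.
\]

\noindent\textit{Frequency cutoffs.} Fix $\chi\in C_c^\infty(\mathbb C;[0,1])$ with $\chi(w)=1$ for $|w|\leq1$ and $\chi(w)=0$ for $|w|\geq2$. Set
\[
\psi=\chi(p_j/a),\qquad g=(1-\psi^2)/p_j,\qquad \Psi=\psi(D),\qquad G=g(D).
\]
For $|\beta|\geq1$ we claim that
\begin{equation}\label{symbol}
|\partial^\beta p_j|\lesssim\ell^{|\beta|}\max(a,|p_j|).
\end{equation}
Indeed, $r_j\leq\ell$ and $a\ell=\tau$, so (i) gives $|\partial^\beta\sigma_j|\lesssim a\ell^{|\beta|}$. The same bound holds for $\partial^\beta p$ when $|\xi|\leq2\tau$. When $|\xi|\geq2\tau$, we have $|\partial^\beta p|\lesssim|\xi|\lesssim|p_j|$. This proves \eqref{symbol}. By the chain rule,
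\[
|\partial^\beta\psi|\lesssim\ell^{|\beta|},\qquad|\partial^\beta g|\lesssim a^{-1}\ell^{|\beta|}\qquad\text{for all }\beta.
\]

Take $\phi\in C_c^\infty((-1,1)^d)$ equal to one near the origin. Multiplying the convolution kernels of $\Psi$ and $G$ by $\phi(x/r)$, we obtain $r$-local multipliers $\widetilde\Psi=\widetilde\psi(D)$ and $\widetilde G$. On symbols, this operation is convolution with $r^d\Phi(r\,\cdot)$, where $\Phi$ is a Schwartz function with integral one and vanishing moments of all positive orders. Since $\ell/r=\tau^{-\kappa}$, Taylor's formula gives
\begin{equation}\label{truncation}
\|\widetilde\Psi-\Psi\|+\|\widetilde G-G\|\lesssim\tau^{-N}\qquad\text{for every }N.
\end{equation}
By Lemma \ref{geometry}, Young's inequality and \eqref{truncation},
\begin{equation}\label{gain}
\|\widetilde\psi\|_{L^2}^2\lesssim\|\psi\|_{L^2}^2\lesssim\tau^{d-4}a^2,\qquad \|\one_Q\widetilde\Psi\|\lesssim r_j/\ell
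\end{equation}
for all cubes $Q$ of side $C_jr_j$.\\

\noindent\textit{Elimination of the outer frequencies.} Define $U_{j+1}=\Psi U$. It is a contraction with range in $H^2(\R^d)$, and $\|U_{j+1}\|_2^2\lesssim\tau^{d-4}a^2$ by \eqref{HS} and \eqref{gain}. The identity $1=\psi^2+gp_j$ gives
\begin{equation}\label{fixed}
U=\Psi U_{j+1}+G\mathcal E-GWU.
\end{equation}
By (ii), \eqref{rules} and \eqref{scales},
\begin{equation}\label{GW}
GW\prec\lambda_ja_j/a=\lambda_j\tau^{1/4}\leq\tau^{-1/2},
\end{equation}
and the same is true of $\widetilde GW$. Let $B=\sum_{k=0}^{2L-1}(-GW)^k$, so that $B\prec1$. Iterating \eqref{fixed}, we obtain
\begin{equation}\label{expansion}
U=B\Psi U_{j+1}+\mathcal R_{j+1},\qquad \mathcal R_{j+1}=BG\mathcal E+(-GW)^{2L}U.
\end{equation}
Here $\mathcal R_{j+1}\prec\tau^{-L}\max(a^{-1},1)$. By \eqref{scales} and \eqref{GW}, it follows that
\begin{equation}\label{remainder}
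\mathcal R_{j+1}\prec\tau^{-2},\qquad W\mathcal R_{j+1}\prec\tau^{-L}.
\end{equation}
This proves (iv) for $j+1$, with $A_{j+1}=B\Psi$.

Next, $p_j(D)U_{j+1}=\Psi\mathcal E-\Psi WU$. Substituting \eqref{expansion} and using \eqref{remainder}, we get
\[
\big(p_j(D)+\Psi WB\Psi\big)U_{j+1}=\Psi\mathcal E-\Psi W\mathcal R_{j+1}\prec\tau^{-L}.
\]
We replace $\Psi WB\Psi$ with
\[
K=\widetilde\Psi\,W\sum_{k=0}^{2L-1}(-\widetilde GW)^k\,\widetilde\Psi .
\]
The norm of every factor is bounded by a fixed power of $\tau$, so \eqref{truncation} gives $\|K-\Psi WB\Psi\|\lesssim\tau^{-N}$ for every $N$. Therefore
\begin{equation}\label{effective}
(p_j(D)+K)U_{j+1}\prec\tau^{-L}.
\end{equation}
The operator $K$ is $C_{j+1}r$-local for a suitable constant $C_{j+1}$.\\

\noindent\textit{The new perturbation.} For the term $k=0$ in $K$, Theorem \ref{cancellation} and \eqref{gain} give
\[
\widetilde\Psi W\widetilde\Psi\prec\frac{r_j}{\ell}\,\lambda_ja_j=\tau^\kappa\lambda_ja=\lambda_{j+1}a.
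\]
By \eqref{GW}, the terms with $k\geq1$ are dominated by $\lambda_ja_j\tau^{-1/2}=\tau^{-1/4}\lambda_ja$. Hence $K\prec\lambda_{j+1}a$. Write $\E K=\mu(D)$ and define
\[
\sigma_{j+1}=\sigma_j+\mu,\qquad W_{j+1}=K-\E K.
\]
Then \eqref{effective} is (iii) for $j+1$. By Lemma \ref{mean},
\[
|\partial^\beta\mu|\lesssim\tau^\delta\lambda_{j+1}a\,r^{|\beta|}\qquad\text{for all }\delta>0\text{ and all }\beta.
\]
In particular $\E K\prec\lambda_{j+1}a$, which proves (ii). Finally, take $\delta=1/8$. Since $ar=\tau^{1+\kappa}$, we have
\[
\tau^{1/8}\lambda_{j+1}ar\leq\tau^{3/8+\kappa}\leq\tau^{1/2}.
\]
Thus $|\partial^\beta\mu|\lesssim\tau^{1/2}r^{|\beta|-1}$ for all $\beta$. Together with $1\leq r_j\leq r$, this proves (i) for $j+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Composing the identities in (iv), we get
\[
\Pi=AU_J+\mathcal R,\qquad A\prec1,\qquad\mathcal R\prec\tau^{-2},\qquad\|U_J\|_2^2\lesssim\tau^{d-2L}.
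\]
Split $A$ and $\mathcal R$ as in \eqref{splitting}, with $\|A'\|\leq\tau^{1/4}$, $\|\mathcal R'\|\leq1/2$ and $\|A''\|_2,\|\mathcal R''\|_2\leq\tau^{-L}$. Multiplying on the right by $\Pi$ gives
\[
(1-\mathcal R')\Pi=(A'U_J+A''U_J+\mathcal R'')\Pi.
\]
Since $\|(1-\mathcal R')^{-1}\|\leq2$, we conclude that
\[
\T(\Pi)=\|\Pi\|_2^2\lesssim\tau^{1/2}\tau^{d-2L}+\tau^{-2L}.
\]
This is at most $\tau^{d+1-2L}$ for large $\tau$.
\end{proof}

\begin{rem}\label{lattice}
Stationarity under all translations makes $\E K$ a Fourier multiplier, so that Lemma \ref{geometry} applies at the next step. For a potential that is stationary only under $\mathbb Z^d$, the operator $\E K$ is merely periodic, and the argument does not apply.
\end{rem}

\section{Continuity estimate for the density of states}\label{sec_ids}

Here $V$ is real-valued. We first bound the density of states in terms of the small singular values of $P_\tau$, and then deduce Theorem \ref{main_ids}.

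\subsection{Relating the density of states with the conjugated operator}
The next estimate does not require mixing.

\begin{prop}\label{transfer}
Let $V$ be a real stationary potential with $|V|\leq M$. Let $|E|\leq E_0$, $\tau\geq\max(1,(M+E_0)^{1/2})$, $0<t\leq1$ and $0<\eps<1$. Then
\[
\nu([E-\eps,E+\eps])\leq\frac52\,\T\big(\one_{[0,t]}(|P_\tau|)\big)+C_d\,\frac{\tau^d\log(500\tau^2/t)}{|\log\eps|}.
\]
\end{prop}

\begin{proof}
Write $\rho=\nu([E-\eps,E+\eps])$, $m=\T(\one_{[0,t]}(|P_\tau|))$ and $q=V-E$, so that $|q|\leq\tau^2$. Consider
\[
P(z)=(D+ze_1)^2+q,\qquad|z|<3\tau.
\]
We have $P(i\tau)=P_\tau$. For real $z$, we have $P(z)=e^{-izx_1}(H-E)e^{izx_1}$, and hence
\begin{equation}\label{real_z}
\T\big(\one_{[-\eps,\eps]}(P(z))\big)=\rho.
\end{equation}

\noindent\textit{Removing the high frequencies.} Let $\Pi_0=\one_{\{|\xi|\leq20\tau\}}(D)$ and $\Pi_1=1-\Pi_0$. Then $\T(\Pi_0)=c_d\tau^d$. For $|\xi|\geq20\tau$ we have $|(\xi+ze_1)^2|\geq271\tau^2$. By a Neumann series, $\Pi_1P(z)\Pi_1$ is invertible on $\Ran\Pi_1$. Its inverse $\Gamma(z)$, extended by zero on $\Ran\Pi_0$, is holomorphic with values in $\Alg$, and $\|\Gamma(z)\|\leq(200\tau^2)^{-1}$. The Schur complement
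\[
S(z)=\Pi_0\big(P(z)-q\Gamma(z)q\big)\Pi_0
\]
is holomorphic, and $\|S(z)\|\leq486\tau^2$ for $|z|\leq2\tau$. We take functions of $|S|$ in the algebra $\Pi_0\Alg\Pi_0$, on which the trace is finite. Block multiplication gives
\begin{equation}\label{schur}
P(1-\Gamma q)\Pi_0=S=\Pi_0(1-q\Gamma)P,\qquad \Pi_1=\Gamma(P-q\Pi_0)
\end{equation}
on $H^2(\R^d)$.

Let $z$ be real and let $0\neq u\in\Ran\one_{[-\eps,\eps]}(P(z))$. By \eqref{schur}, $\|\Pi_1u\|\leq\|u\|/100$. So $\Pi_0u\neq0$, and
\[
\|S\Pi_0u\|\leq\tfrac{201}{200}\,\eps\|u\|\leq2\eps\|\Pi_0u\|.
\]
Consequently $\one_{[0,2\eps]}(|S|)\Pi_0u\neq0$. Lemma \ref{comparison} and \eqref{real_z} yield
\begin{equation}\label{count_real}
\T\big(\one_{[0,2\eps]}(|S(z)|)\big)\geq\rho,\qquad z\in[-2\tau,2\tau].
\end{equation}

Now let $z=i\tau$ and $0\neq w\in\Ran\one_{[0,t]}(|S|)$. The function $u=(1-\Gamma q)w$ satisfies $\|u\|\geq\|w\|$ and $\|P_\tau u\|=\|Sw\|\leq t\|u\|$. Hence $\one_{[0,t]}(|P_\tau|)u\neq0$, and Lemma \ref{comparison} yields
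\begin{equation}\label{count_complex}
\T\big(\one_{[0,t]}(|S(i\tau)|)\big)\leq m.
\end{equation}

\noindent\textit{A subharmonic function.} Define
\[
F(z)=\T\Big(\log\frac{\eps^2+S(z)^*S(z)}{(500\tau^2)^2}\Big).
\]
This function is smooth, and $F\leq0$ for $|z|\leq2\tau$. Put $X=(\eps^2+S^*S)^{-1}$ and $S'=\partial_zS$. Then $\partial_{\overline z}F=\T(XS'^*S)$. By cyclicity of the trace,
\[
\partial_z\partial_{\overline z}F=\T\big(XS'^*(1-SXS^*)S'\big)=\eps^2\,\T\big(XS'^*(\eps^2+SS^*)^{-1}S'\big)\geq0.
\]
So $F$ is subharmonic. By \eqref{count_real}, $F\leq-2\rho|\log\eps|$ on $[-2\tau,2\tau]$. In the upper half-disc of radius $2\tau$, the harmonic measure of this segment seen from $i\tau$ is $1-\frac4\pi\arctan\frac12>\frac25$. Therefore
\[
F(i\tau)\leq-\tfrac45\,\rho\,|\log\eps|.
\]
On the other hand, \eqref{count_complex} and the spectral theorem give
\[
F(i\tau)\geq-2m|\log\eps|-2\,\T(\Pi_0)\log(500\tau^2/t).
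\]
The proposition follows from these two inequalities.
\end{proof}

\subsection{Log-H\"older continuity}
Given $\theta<1$, choose an integer $L\geq2$ with $(d+1)/(2L)\leq1-\theta$, and set
\[
\tau=|\log\eps|^{1/(2L)},\qquad t=\tau^{-L}.
\]
If $\eps$ is small enough, Propositions \ref{key} and \ref{transfer} both apply. They give
\[
\nu([E-\eps,E+\eps])\lesssim\tau^{d+1-2L}+\tau^{d-2L}\log\tau\lesssim|\log\eps|^{-1+\frac{d+1}{2L}}\leq|\log\eps|^{-\theta}.
\]
For the remaining $\eps\leq1/2$, the estimate follows from $\nu([-E_0-1,E_0+1])<\infty$ by enlarging the constant. This proves Theorem \ref{main_ids}.

\section{Lower estimate for the solutions}\label{sec_landis}

We turn to Theorem \ref{main_landis}. Proposition \ref{key} first gives a Carleman estimate with a linear weight, on balls whose radius is any fixed power of $\tau$.

\begin{prop}\label{carleman}
Let $V\in\mathscr V(M)$, let $n\geq1$ be an integer and put $L=nd+d+3$. Almost surely, for all sufficiently large integers $\tau$,
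\[
\|e^{\tau x_1}f\|_{L^2}\leq4\tau^L\|e^{\tau x_1}(H-E)f\|_{L^2}
\]
for all $E\in[-E_0,E_0]$ and all $f\in H^2(\R^d)$ supported in $B_{2\tau^n}$.
\end{prop}

\begin{proof}
We display the energy by writing $P_{\tau,E}$ and $\Pi_{\tau,E}=\one_{[0,\tau^{-L}]}(|P_{\tau,E}|)$. Let $B=B_{2\tau^n}$. Choose a set $\mathscr E_\tau\subset[-E_0,E_0]$ with $\lesssim\tau^L$ elements such that every point of the interval is within $\tau^{-L}/4$ of $\mathscr E_\tau$. By Chebyshev's inequality, \eqref{HS} and Proposition \ref{key},
\[
\Prob\Big(\max_{E'\in\mathscr E_\tau}\|\Pi_{\tau,E'}\one_B\|_{\HS}>\tfrac12\Big)\lesssim\tau^L\,\tau^{nd}\,\tau^{d+1-2L}=\tau^{-2}.
\]
By the Borel--Cantelli lemma, almost surely this event occurs for only finitely many integers $\tau$. For the other values of $\tau$, the function $w=e^{\tau x_1}f$ satisfies
\[
\|w\|\leq\|\Pi_{\tau,E'}w\|+\tau^L\|P_{\tau,E'}w\|\leq\tfrac12\|w\|+\tau^L\|P_{\tau,E}w\|+\tau^L|E-E'|\,\|w\|
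\]
for every $E'\in\mathscr E_\tau$. Choosing $E'$ with $|E-E'|\leq\tau^{-L}/4$ gives the claim.
\end{proof}

Fix a realization for which Proposition \ref{carleman} holds for all positive integers $n$ and $E_0$. Given $\delta>0$, choose $n>1/\delta$. For large $R$ let $\tau=\lceil R^{1/n}\rceil$, so that $B_{2R}\subset B_{2\tau^n}$. Take $\chi\in C_c^\infty(B_{5R/3})$ equal to one on $B_{4R/3}$, with first and second derivatives bounded uniformly in $R$. If $Hu=Eu$ in $B_{2R}$, Caccioppoli's inequality gives
\[
\|(H-E)(\chi u)\|_{L^2}=\|2\nabla\chi\cdot\nabla u+u\Delta\chi\|_{L^2}\lesssim\|u\|_{L^2(B_{2R}\setminus B_R)}.
\]
Applying Proposition \ref{carleman} to $f=\chi u$, we obtain
\[
\|u\|_{L^2(B_R)}\lesssim\tau^Le^{3\tau R}\,\|u\|_{L^2(B_{2R}\setminus B_R)}.
\]
Since $\tau R\leq2R^{1+1/n}$ and $1/n<\delta$, this implies the inequality of Theorem \ref{main_landis} for all large $R$.

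Finally, suppose that $u$ is a solution in $\R^d$ with $|u(x)|\leq C\exp(-|x|^{1+\delta})$. The inequality just proved, with $\delta/2$ in place of $\delta$, gives
\[
\|u\|_{L^2(B_R)}\leq C'R^{d/2}\exp\big(R^{1+\delta/2}-R^{1+\delta}\big).
\]
Letting $R\to\infty$, we get $u=0$. This proves Theorem \ref{main_landis}.

\appendix

\section{Cancellation for mixing operators}

Here we prove Theorem \ref{cancellation}. We use two known inequalities. The first is Ibragimov's covariance inequality \cite{Ib}, applied to real and imaginary parts.

\begin{lem}\label{ibragimov}
Let $S,S'\subset[-R,R]^d$ with $\dist(S,S')\geq r$. Let $\zeta$ and $\zeta'$ be bounded complex random variables, measurable with respect to $\F(S)$ and $\F(S')$ respectively. Then
\[
|\E(\zeta\zeta')-\E\zeta\,\E\zeta'|\leq16\,\alpha(r,R)\,\|\zeta\|_{L^\infty}\|\zeta'\|_{L^\infty}.
\]
\end{lem}

The second is the noncommutative Burkholder--Gundy inequality of Pisier and Xu \cite{PX}. We denote the Schatten norms by $\|X\|_{\mathfrak S_s}=(\Tr|X|^s)^{1/s}$.

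\begin{lem}\label{pisier_xu}
Let $2\leq s<\infty$, and let $(Y_k)$ be a finite sequence of bounded martingale differences with values in $\mathfrak S_s$. Then
\[
\E\Big\|\sum_kY_k\Big\|_{\mathfrak S_s}^s\leq C_s\,\E\Tr\Big(\sum_kY_k^*Y_k\Big)^{s/2}+C_s\,\E\Tr\Big(\sum_kY_kY_k^*\Big)^{s/2}.
\]
\end{lem}

The result of \cite{PX} gives this for matrices, with a constant independent of their size. The form above follows by compressing to finite-dimensional subspaces.

\begin{proof}[Proof of Theorem \ref{cancellation}]
Let $A=\Psi W\Psi$. Its norm is bounded by a fixed power of $\tau$. We will show that for every $\delta>0$ and every even integer $s\geq2$,
\begin{equation}\label{moment}
\T(|A|^s)\lesssim\tau^C(\tau^\delta\gamma a)^s.
\end{equation}
In this proof, exponents denoted by $C$ are independent of $s$, $\delta$ and $N$, while the implicit constants may depend on them. The estimate \eqref{moment} suffices. Indeed, with $h=\tau^{2\delta}\gamma a$ and $A''=A\one_{(h,\infty)}(|A|)$, we have
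\[
\|A-A''\|\leq h,\qquad\|A''\|_2^2\leq h^{2-s}\,\T(|A|^s)\lesssim h^2\tau^{C-\delta s},
\]
and $s$ can be taken arbitrarily large.\\

\noindent\textit{Reduction to a finite sum.} Tile $\R^d$ by cubes of side $r$. Let $\Lambda$ be a cube made of tiles, of side $\lesssim\tau^C$, which contains the neighborhood of $Q_0$ of radius $s+1$ times the sum of the ranges of the three factors of $A$. Put $X=\Psi\one_\Lambda W\Psi$. By locality,
\[
\one_{Q_0}(A^*A)^{s/2}\one_{Q_0}=\one_{Q_0}(X^*X)^{s/2}\one_{Q_0},
\]
so $\T(|A|^s)\leq\E\|X\|_{\mathfrak S_s}^s$.

Divide the tiles of $\Lambda$ into $5^d$ classes according to their positions modulo $5$. It is enough to estimate the contribution of one class $Q_1,\dots,Q_n$, where $n\lesssim\tau^C$. The sets $Q_k^r$ are at mutual distance at least $2r$. The operators
\[
W_k=\one_{Q_k}W=\one_{Q_k}W\one_{Q_k^r}
\]
are $\F(Q_k^r)$-measurable and have mean zero. From here on, $\|\cdot\|_{\mathrm{op}}$ is the operator norm for a fixed $\omega$. Split $W=W'+W''$ as in \eqref{splitting}. By \eqref{HS}, if $N$ is large enough,
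\begin{equation}\label{local_moment}
\E\|W_k\|_{\mathrm{op}}^s\lesssim(\tau^\delta a)^s+\|W''\|^{s-2}\,r^d\tau^{-2N}\lesssim(\tau^\delta a)^s.
\end{equation}
Since $\Psi$ is normal, $\|\Psi\one_Q\|=\|\one_Q\Psi\|$. Thus the hypotheses give
\begin{equation}\label{psi_bounds}
\|\Psi\one_{Q_k}\|+\|\one_{Q_k^r}\Psi\|\lesssim\gamma,\qquad\|\Psi\one_{\Lambda^r}\|_{\HS}=\|\one_{\Lambda^r}\Psi\|_{\HS}\lesssim\tau^C.
\end{equation}

\noindent\textit{The conditional means.} Let $\F_k=\F(Q_1^r\cup\dots\cup Q_k^r)$, with $\F_0$ trivial, and let $Z_k=\E[W_k\,|\,\F_{k-1}]$ in the weak sense. For fixed unit vectors $e,f$, apply Lemma \ref{ibragimov} to $\langle W_kf,e\rangle$ and $\overline{\langle Z_kf,e\rangle}$. This gives
\[
\E|\langle Z_kf,e\rangle|^2\leq16\,\alpha(r,R)\|W\|^2,
\]
where $R\lesssim\tau^C$ is such that $\Lambda^r\subset[-R,R]^d$. Expanding in the singular vectors of $\Psi\one_{Q_k}$ and $\one_{Q_k^r}\Psi$, we deduce
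\[
\E\|\Psi Z_k\Psi\|_{\HS}^2\leq16\,\alpha(r,R)\,\|W\|^2\,\|\Psi\one_{Q_k}\|_{\HS}^2\,\|\one_{Q_k^r}\Psi\|_{\HS}^2.
\]
By \eqref{mixing} and $r\geq\tau^\kappa$, the right-hand side is $\lesssim\tau^{-N}$ for every $N$. We also have $\|\Psi Z_k\Psi\|_{\mathfrak S_s}\leq\|\Psi Z_k\Psi\|_{\HS}\lesssim\tau^C$ almost surely. Hence
\begin{equation}\label{drift}
\E\Big\|\sum_k\Psi Z_k\Psi\Big\|_{\mathfrak S_s}^s\lesssim\tau^{-N}\qquad\text{for every }N.
\end{equation}

\noindent\textit{The martingale.} The operators $Y_k=\Psi(W_k-Z_k)\Psi$ are martingale differences for the filtration $(\F_k)$. Let $w=\max_k\|W_k-Z_k\|_{\mathrm{op}}$. By \eqref{local_moment} and the conditional Jensen inequality,
\[
\E w^s\lesssim n(\tau^\delta a)^s\lesssim\tau^C(\tau^\delta a)^s.
\]
Since $W_k-Z_k=\one_{Q_k}(W_k-Z_k)\one_{Q_k^r}$, the first bound in \eqref{psi_bounds} gives the operator inequalities
\[
Y_k^*Y_k\lesssim\gamma^2w^2\,\Psi^*\one_{Q_k^r}\Psi,\qquad Y_kY_k^*\lesssim\gamma^2w^2\,\Psi\one_{Q_k}\Psi^*.
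\]
The sets $Q_k^r$ are disjoint and contained in $\Lambda^r$. Summing over $k$, and using $\|\Psi\|\lesssim1$ and the second bound in \eqref{psi_bounds}, we obtain
\[
\Tr\Big(\sum_kY_k^*Y_k\Big)^{s/2}+\Tr\Big(\sum_kY_kY_k^*\Big)^{s/2}\lesssim\tau^C\gamma^sw^s.
\]
Lemma \ref{pisier_xu} now gives $\E\|\sum_kY_k\|_{\mathfrak S_s}^s\lesssim\tau^C(\tau^\delta\gamma a)^s$. Together with \eqref{drift}, this proves \eqref{moment} and the theorem.
\end{proof}

\end{document}
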